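\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BP}{{\rm BP}}
\newcommand{\HC}{{\rm HC}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\title{Dimensional Reduction for Extended Probes and the Fractal Dimension of Branched Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brydges and Imbrie expressed certain correlation functions of branched polymers in $D+2$ dimensions through those of a repulsive gas in $D$ dimensions. We extend their formulas from points to probes of arbitrary transverse size. We also give two-sided bounds for the $n$-tree function when the roots leave the $D$-dimensional subspace. In three dimensions these determine the function up to constants, at all positions and all subcritical activities.

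The main application concerns the uniformly random polymer of $N$ hard spheres in $\R^3$. Using disks as probes, we prove that its $R$-neighborhood has volume of order $NR$ for all $1\le R\le\sqrt N$, with a Gaussian upper tail of the optimal order. It follows that every subsequential scaling limit almost surely has Hausdorff and Minkowski dimension exactly $2$.
\end{abstract}

\section{Introduction and Main Results}\label{s1}

Fix $D\ge1$ and write points of $\R^{D+2}$ as $y=(x,z)$, with $x\in\R^D$ and $z\in\C$. The total weight of branched polymers with $N$ monomers, modulo translations, is
\begin{equation}\label{aN}
a_N=\frac1{N!}\sum_T\int dy_2\cdots dy_N\prod_{ij\in T}\frac{U'_{ij}}{\pi}\prod_{ij\notin T}U_{ij}.
\end{equation}
In this formula $y_1=0$, $T$ runs over the trees on $\{1,\dots,N\}$, $U_{ij}=U(|y_i-y_j|^2)$ and $U'_{ij}=U'(|y_i-y_j|^2)$. The function $U:[0,\infty)\to[0,1]$ is nondecreasing with limit $1$. Either it is $C^1$ and $U'(|y|^2)$ is integrable on $\R^{D+2}$, or it is the \emph{hard-sphere} function $\one_{t\ge1}$. In the latter case $U'/\pi$ is $1/2\pi$ times surface measure on the unit sphere. Let $\zeta_c$ be the radius of convergence of $\sum a_N\zeta^N$. Our $\zeta$ is $2\pi$ times the polymer activity of \cite{BI03a,BI03b}.

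The repulsive gas at activity $-\zeta$ in a box $\Lambda\subset\R^D$ has partition function
\[
Z_\Lambda=\sum_{M\ge0}\frac{(-\zeta)^M}{M!}\int_{\Lambda^M}dx_1\cdots dx_M\prod_{i<j}U(|x_i-x_j|^2).
\]
We write $\langle\cdot\rangle_\Lambda$ for the associated normalized signed expectation, and a superscript ${\rm T}$ for truncation. Brydges and Imbrie \cite{BI03a} proved that $|\Lambda|^{-1}\log Z_\Lambda\to-\sum a_N\zeta^N$, confirming for this model the dimensional reduction of Parisi and Sourlas \cite{PS81}. For hard spheres in $\R^3$ this gives
\begin{equation}\label{tree}
a_N=\frac{N^{N-1}}{N!},\qquad \zeta_c=e^{-1},\qquad \tau:=\sum_Na_N\zeta^N\ \text{ satisfies }\ \tau e^{-\tau}=\zeta .
\end{equation}

In \cite{BI03b} they treated correlation functions, and derived the two-point scaling function and the exponent $\nu=\frac12$ in $\R^3$. Kenyon and Winkler \cite{KW09} then found the law of the projection of a random polymer onto a line, and showed that its diameter is of order $\sqrt N$. Further generalizations are due to M\'esz\'aros and Postnikov \cite{MP13} and to Helmuth \cite{Hel16}, whose results include projection laws in all dimensions and some non-spherical monomers.

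One therefore expects a large polymer in $\R^3$ to be a set of dimension $1/\nu=2$. The two-point function supplies the lower bound. It cannot supply the upper bound, since it does not see parts of the polymer that are spread out but carry little mass. We know of no earlier upper bound below $3$. To obtain one we need correlation functions that detect whether a region is hit at all.
\bigskip

{\bf Correlation Functions}

A \emph{probe} is a measurable function $V:\R^D\times[0,\infty)\to[0,1]$ such that $V(x,t)$ is nondecreasing and right-continuous in $t$, $V(x,\infty)=1$, and $\|V\|:=\int(1-V(x,0))\,dx<\infty$. Its Stieltjes derivative in $t$ is denoted by $V'$. Given probes $V_1,\dots,V_n$ at transverse positions $w_1=0,w_2,\dots,w_n\in\C$, put $u_{ai}=V_a(x_i,|z_i-w_a|^2)$ and $u_{ij}=U_{ij}$. Define
\begin{equation}\label{GBP}
G_\BP[V_1,\dots,V_n]=\sum_{M\ge0}\frac{\zeta^M}{M!}\sum_T\int d^2w_2\cdots d^2w_n\,dy_1\cdots dy_M\prod_{e\in T}\frac{u'_e}{\pi}\prod_{e\notin T}u_e .
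\end{equation}
Here $e$ ranges over monomer--monomer and probe--monomer pairs, and $T$ over the trees formed from such pairs that span all $n+M$ vertices. We call such a configuration a \emph{cluster}. In the gas, the probe $V_a$ defines the observable $O_a=\prod_iV_a(x_i,0)$, the product being over all particles.

\begin{theorem}\label{th1}
For $|\zeta|<\zeta_c$ the series \eqref{GBP} converges absolutely, and
\begin{equation}\label{red}
G_\BP[V_1,\dots,V_n]=(-1)^{n-1}\lim_{\Lambda\nearrow\R^D}\langle O_1;\dots;O_n\rangle^{\rm T}_\Lambda .
\end{equation}
The identity also holds order by order in $\zeta$.
\end{theorem}

Both formulas of \cite[Theorem 1.1]{BI03b} are special cases, as we check in Section~\ref{s2}. Theorem~\ref{th1} follows quickly from a known planar identity. It is close in spirit to the multispecies formulas of \cite{BI03b} and to Cardy's treatment of walls \cite{Car03}. Its value is that the right side does not depend on the transverse size of the probes.

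The first formula of \cite[Theorem 1.1]{BI03b} concerns $n$ polymers whose roots lie in $\R^D\times\{0\}$. For general roots $y_1,\dots,y_n\in\R^{D+2}$ let
\[
\gamma_\BP(y_1,\dots,y_n)=\sum_{p\ge0}\frac{\zeta^p}{p!}\sum_F\int dy_{n+1}\cdots dy_{n+p}\prod_{ij\in F}\frac{U'_{ij}}\pi\prod_{\substack{ij\notin F\\ \max(i,j)>n}}U_{ij},
\]
where $F$ runs over the forests on $\{1,\dots,n+p\}$ with exactly one root in each tree. Let $\gamma_\HC(x_1,\dots,x_n)$ be the infinite volume expectation of $\prod_{a\le n}\prod_iU(|x_a-x'_i|^2)$, where the $x_i'$ are the particles of the gas. These are the functions $g^{(n)}_\BP$ and $g^{(n)}_\HC$ of \cite{BI03b}, with the activities of the roots and the factors $U$ between roots removed.

\begin{theorem}\label{th2}
Let $0\le\zeta<\zeta_c$.

{\rm(i)} Let $y_a=(x_a,z_a)$ with the $x_a$ distinct, and let $\lambda=\max_{a<b}|y_a-y_b|/|x_a-x_b|$. Then
\begin{equation}\label{sandwich}
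\gamma_\HC(x_1,\dots,x_n)\le\gamma_\BP(y_1,\dots,y_n)\le\gamma_\HC(\lambda x_1,\dots,\lambda x_n).
\end{equation}

{\rm(ii)} For hard spheres in $\R^3$, put $\xi=(1-\tau)^{-1}$. For all distinct $y_1,\dots,y_n$,
\[
\gamma_\BP(y_1,\dots,y_n)\asymp\xi\,\min_S\prod_{ab\in S}\min\{1+|y_a-y_b|,\ \xi\},
\]
where $S$ runs over the trees on $\{1,\dots,n\}$ and the implied constants depend only on $n$.
\end{theorem}

When all $z_a$ vanish we have $\lambda=1$, and \eqref{sandwich} is the identity of Brydges and Imbrie.
\bigskip

{\bf The Fractal Dimension in $\R^3$}

For hard spheres in $\R^3$, let $\PP_N$ be the probability measure obtained by normalizing \eqref{aN}. Let $Y=\{y_1,\dots,y_N\}$ be the set of centers. We write $Y^R$ for the closed $R$-neighborhood of $Y$ and $|Y^R|$ for its volume. The following is our main result.

\begin{theorem}\label{th3}
There are absolute constants $c,C,\lambda_1>0$ such that, for all $N$ and all $1\le R\le\sqrt N$,
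\begin{align}
\PP_N\big(|Y^R|\ge\lambda NR\big)&\le C\exp(-c\lambda^2N/R^2)&&(\lambda\ge\lambda_1),\label{upper}\\
\PP_N\big(|Y^R|\ge\lambda NR\big)&\ge \tfrac12\exp(-8\lambda^2N/R^2)&&(1\le\lambda\le R/4),\label{sharp}\\
\E_N\big[NR/|Y^R|\big]&\le C.\label{lower}
\end{align}
In particular $\E_N|Y^R|\asymp NR$.
\end{theorem}

Thus it takes of order $N/R^2$ balls of radius $R$ to cover the polymer, at every scale and with no logarithmic correction.

\begin{corollary}\label{cor}
Let $K_N=Y/\sqrt N$ and $\mu_N=N^{-1}\sum_i\delta_{y_i/\sqrt N}$. The laws of $(K_N,\mu_N)$ are tight for the Hausdorff and weak topologies. Every subsequential limit $(K,\mu)$ almost surely satisfies
\[
\dim_{\rm Hausdorff}K=\dim_{\rm Minkowski}K=2,\qquad 0<\limsup_{r\to0}\frac{|K^r|}{r}\le C,
\]
and $\log\mu(B(y,r))/\log r\to2$ as $r\to0$ for $\mu$-almost every $y$.
\end{corollary}

We do not prove that the limit is unique, or that $K$ equals the support of $\mu$. The results on dimension are for the hard-sphere model only.

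Section~\ref{s2} proves the reduction formulas. Section~\ref{s3} solves the one-dimensional gas and deduces Theorem~\ref{th2}(ii), \eqref{sharp} and \eqref{lower}. The rest of the paper is mainly devoted to \eqref{upper}. The probes are wide disks of unit thickness. By Theorem~\ref{th1}, the total weight of clusters with $n$ disks does not depend on their radii. On the other hand, a polymer with a large neighborhood offers too many places to attach disks. Section~\ref{s4} turns this into a bound averaged over the size of the polymer, and Section~\ref{s5} removes the average.

\section{The Tree Formula and Dimensional Reduction}\label{s2}

The input is a planar identity that goes back to \cite{BW88,BI03a}.

\begin{lemma}\label{planar}
For each pair $e=ij$ in $\{1,\dots,m\}$, let $u_e:[0,\infty)\to[0,1]$ be nondecreasing and right-continuous with limit $1$. Put $t_e=|z_i-z_j|^2$ and $z_1=0$. Then
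\begin{equation}\label{pl}
\sum_T\int d^2z_2\cdots d^2z_m\prod_{e\in T}\frac{u_e'(t_e)}\pi\prod_{e\notin T}u_e(t_e)=(-1)^{m-1}\sum_{H}\prod_{e\in H}(u_e(0)-1),
\end{equation}
where $T$ runs over the trees and $H$ over the connected graphs on $\{1,\dots,m\}$.
\end{lemma}

If each $u_e$ is either the constant $1$ or a step $\one_{t\ge r_e^2}$ with $r_e>0$, this is the formula for the volume of planar graph polymers in \cite[Section 2]{KW09}; see also \cite{MP13}. A general $u_e$ is the mixture $u_e(0)+\int_{(0,\infty)}\one_{t\ge s}\,du_e(s)$ of such functions. Both sides of \eqref{pl} are affine in each $u_e$, so the general case follows.
\medskip

\emph{Proof of Theorem~\ref{th1}.} Deleting the probes from a cluster leaves a family of polymers. For an upper bound, discard the factors $u_e\le1$ that are neither bonds nor internal to one polymer. Root the cluster at probe $1$ and integrate from the leaves inward. A bond from a polymer down to a probe $b$ contributes at most $1$ when $w_b$ is integrated. The bond up to its parent probe $a$ contributes $\|V_a\|$. So a polymer bonded to $j$ probes contributes at most $\max_a\|V_a\|\sum_NN^ja_N|\zeta|^N<\infty$. At most $n-1$ polymers have $j\ge2$, and those with $j=1$ sum to an exponential. This proves absolute convergence.

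For a set $S$ of probes, let $G_\Lambda[S]$ be the series \eqref{GBP} for these probes, with all $x_i$ restricted to $\Lambda$. Fix the $x_i$ and apply Lemma~\ref{planar} to the transverse variables, with $u_e=1$ between probes. This gives
\[
(-1)^{|S|-1}G_\Lambda[S]=\sum_M\frac{(-\zeta)^M}{M!}\int_{\Lambda^M}dx\sum_{H}\prod_{e\in H}(u_e(0)-1),
\]
where $H$ runs over connected graphs on the probes in $S$ and the $M$ particles. Now expand each factor $u_e(0)=1+(u_e(0)-1)$ in the series for $Z_\Lambda\langle\prod_{a\in S}O_a\rangle_\Lambda$, and sort the graphs into components. The components without a probe resum to $Z_\Lambda$. Hence
\[
Z_\Lambda\Big\langle\prod_{a\in S}O_a\Big\rangle_\Lambda=Z_\Lambda\sum_{\mathcal P}\prod_{B\in\mathcal P}(-1)^{|B|-1}G_\Lambda[B],
\]
with $\mathcal P$ running over the partitions of $S$. This holds for power series, and therefore for $|\zeta|<\zeta_c$. For the single probe $1-\one_\Lambda(x)\one_{t<1}$ the left side is $1$, so $Z_\Lambda\ne0$. After division by $Z_\Lambda$ we have the relation that defines truncated expectations. Dominated convergence as $\Lambda\nearrow\R^D$ completes the proof. \qed
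\medskip

To recover \cite[Theorem 1.1]{BI03b}, first take the single probe $V(x,t)=\prod_aU(|x-x_a|^2+t)$ with distinct $x_a$. By the product rule, a bond to this probe is a bond to one of the points $(x_a,0)$. Thus
\begin{equation}\label{onaxis}
\gamma_\BP\big((x_1,0),\dots,(x_n,0)\big)=\gamma_\HC(x_1,\dots,x_n),
\end{equation}
which is their first formula. Next take $V_a=1-\epsilon_af_a(x)\one_{t<1}$ and extract the coefficient of $\epsilon_1\cdots\epsilon_n$. Every probe is then a leaf, and it inserts $\sum_if_a(x_i)$ in a single polymer. This is their second formula, tested against $f_1,\dots,f_n$.
\medskip

\emph{Proof of Theorem~\ref{th2}(i).} We show that each coefficient of $\gamma_\BP$ increases when the roots move apart continuously. Suppose first that $U$ is $C^1$ and $U'$ has compact support. Let the roots follow $C^1$ paths $y_a(s)$, and let each tree move rigidly with its root. Only the factors $U_{ij}$ between different trees change. If $i$ is in tree $a$ and $j$ is in tree $b$, then
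\[
\frac{d}{ds}U_{ij}=2\pi\,\frac{U'_{ij}}{\pi}\,(y_i-y_j)\cdot(\dot y_a-\dot y_b).
\]
The differentiated factor is a new bond that joins the two trees. A given joined tree arises once from each bond on its path from $a$ to $b$, and the vectors $y_i-y_j$ along this path add up to $y_a-y_b$. We obtain the Ward identity
\begin{equation}\label{ward}
\frac d{ds}\gamma_\BP=\pi\sum_{a<b}\gamma^{ab}\,\frac d{ds}|y_a-y_b|^2 .
\end{equation}
Here $\gamma^{ab}$ is defined like $\gamma_\BP$, except that the roots $a$ and $b$ lie in the same tree and are not bonded to each other. Its coefficients are nonnegative.

For $0\le s\le1$, all distances between roots are nondecreasing along each of the paths
\[
(x_a,\,sz_a)\qquad\text{and}\qquad\big(\sqrt{1+s(\lambda^2-1)}\,x_a,\ \sqrt{1-s}\,z_a\big).
\]
Together with \eqref{onaxis} this proves \eqref{sandwich} order by order in $\zeta$.

For general $U$, we approximate by functions of the kind just treated and pass to the limit in each coefficient. If $U$ is $C^1$, it suffices to cut off $U'$. For hard spheres we smooth the step. The coefficients converge because the roots are distinct, so that for a pair $ij\notin F$ with $\max(i,j)>n$ the set $\{|y_i-y_j|=1\}$ is null for the product of the bond measures. \qed
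\medskip

For $n=2$, \eqref{ward} is the Ward identity of \cite{BI03b}. For hard spheres, the coefficient of $\zeta$ in $\gamma_\BP$ is $1/2\pi$ times the surface area of a union of balls. At that order the monotonicity is known from the work of Bezdek and Connelly \cite{BC02} on the Kneser--Poulsen conjecture, which builds on \cite{Csi98}.

\section{Green's Functions for Hard Spheres in Three Dimensions}\label{s3}

From now on $D=1$ and $U(t)=\one_{t\ge1}$. The letters $c,C$ denote positive absolute constants that may change from line to line. Put
\[
\alpha_N=e^{-N}a_N\asymp N^{-3/2},\qquad\beta_N=N\alpha_N\asymp N^{-1/2},\qquad\beta_0=1 .
\]

Let $Z(L)$ be the partition function of the gas in an interval of length $L$, with $Z(L)=1$ for $L\le0$. Integrating over the position of the last particle gives $Z'(L)=-\zeta Z(L-1)$ for $L>0$. Set $\kappa(s)=e^{\tau s}Z(s-1)$ for $s\ge0$, and $\kappa(s)=0$ for $s<0$. Since $\zeta e^\tau=\tau$, we find $\kappa(s)=1+\tau\int_{s-1}^s\kappa$ for $s\ge0$. Therefore
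\[
\kappa(s)=\sum_{m\ge0}\tau^m\,\PP(S_m\le s),
\]
where $S_m$ is a sum of $m$ independent uniform variables on $[0,1]$. In particular $\kappa(\infty)=\xi$. Wald's identity gives $\sum_m\PP(S_m\le s)\le2(1+s)$, while $\kappa(s)\ge\sum_{m\le s}\tau^m$. So $\kappa(s)\asymp\min\{1+s,\xi\}$ for $s\ge0$.

Points $x_1<\dots<x_n$ with gaps $\ell_1,\dots,\ell_{n-1}$ split the gas into independent intervals. Using $Z(L)\sim\xi e^{-\tau(L+1)}$ for the two outer intervals and for the normalization, we obtain
\begin{equation}\label{cav}
\gamma_\HC(x_1,\dots,x_n)=e^\tau\xi\prod_{a=1}^{n-1}e^{\tau\ell_a}Z(\ell_a-2).
\end{equation}
The factor belonging to a gap $\ell$ is $e^{\tau\ell}$ if $\ell\le1$, and $e^\tau\kappa(\ell-1)$ if $\ell\ge1$. In both cases it is comparable to $f(\ell):=\min\{1+\ell,\xi\}$.
\medskip

\emph{Proof of Theorem~\ref{th2}(ii).} A random unit vector $\omega$ satisfies $|\omega\cdot y|<|y|/n^2$ with probability $n^{-2}$ for each $y\ne0$. So after a rotation we may assume that $\lambda\le n^2$ in \eqref{sandwich}. For points on a line, the product of $f$ over the edges of a spanning tree is smallest for the path through consecutive points. The claim now follows from \eqref{cav} and $f(\lambda\ell)\le\lambda f(\ell)$. \qed
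\bigskip

{\bf Cutting a Polymer in Two}

We need a version of the Ward identity with an observable inserted. Let $A$ and $B$ be independent polymers with laws $\PP_k$ and $\PP_{N-k}$, and let $\E_{k,N-k}$ denote their joint expectation. Let $\chi(y)$ be the indicator that $\dist(A,B+y)\ge1$. Write $y_{ij}=y_i-y_j$.

\begin{lemma}\label{cut}
Let $\Phi$ be a bounded translation-invariant function of finite sets such that $y\mapsto\Phi(A\cup(B+y))$ is always Lipschitz and constant near infinity. Let $X$ be a $C^1$ vector field with $X=O(|y|^{-3})$ and $\dv X$ integrable. Then
\begin{multline}\label{cutf}
2\pi\alpha_N\,\E_N\Big[\Phi(Y)\sum_{i\ne j}y_{ij}\cdot X(y_{ij})\Big]\\
=-\sum_{k=1}^{N-1}\beta_k\beta_{N-k}\,\E_{k,N-k}\int\chi(y)\,\dv\big[\Phi(A\cup(B+y))X(y)\big]\,dy .
\end{multline}
\end{lemma}

\emph{Proof.} The set $\{\chi=0\}$ is the union of the open unit balls centered at the points $p-p'$, with $p\in A$ and $p'\in B$. These centers are almost surely distinct. By the divergence theorem, minus the integral in \eqref{cutf} is a sum over $(p,p')$ of surface integrals of $\Phi\,X(y)\cdot(p'+y-p)$. Each is taken over those $y$ for which $p'+y$ touches $p$ and there is no overlap.

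Surface measure is $2\pi$ times the bond measure, and $ka_k$ is the weight of polymers with one marked monomer. So the right side of \eqref{cutf} is $2\pi$ times an integral over polymers of size $N$ with two marked monomers, at $0$ and $y$, and a marked bond on the path between them. The bond vectors $p'+y-p$ along this path add up to $y$. \qed
\medskip

Let $g_N(|y|)=\sum_kka_k(N-k)a_{N-k}\E_{k,N-k}\chi(y)$. This is the coefficient of $\zeta^N$ in $\zeta^2U(|y|^2)\gamma_\BP(0,y)$, which equals $\tau^2\xi\kappa(|y|-1)$ by \eqref{onaxis} and \eqref{cav}. By Lagrange inversion, the coefficient of $\zeta^N$ in $\tau^j\xi$ is $N^{N-j}/(N-j)!\le Na_N$ for $j\le N$, and zero for $j>N$. Hence $g_N(\ell)\le2\ell Na_N$.

Taking $\Phi=1$ and $X$ radial in \eqref{cutf} shows that $a_N\E_N\sum_{i\ne j}\delta_{|y_{ij}|}$ is the measure $2\ell\,dg_N(\ell)$. Consequently
\begin{equation}\label{pairs}
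\E_N\#\{(i,j):i\ne j,\ |y_{ij}|\le\rho\}\le4N\rho^2\qquad(\rho>0).
\end{equation}

\emph{Proof of \eqref{lower}.} Let $Q$ count the pairs $(i,j)$ with $|y_{ij}|\le2R$, including those with $i=j$. The Cauchy--Schwarz inequality for $\sum_i\one_{B(y_i,R)}$ gives $N^2|B(0,R)|\le Q\,|Y^R|$. By \eqref{pairs}, $\E_NQ\le17NR^2$. \qed
\medskip

We also use the projection theorem of Kenyon and Winkler \cite[Section 3]{KW09}. Under $\PP_k$, list the $x$-coordinates in increasing order and subtract the smallest. The result has the law of the ordered distances from vertex $1$ in a uniform labeled tree on $k$ vertices whose edges have independent uniform lengths in $[0,1]$. The height of such a tree exceeds $h$ with probability at most $Ce^{-ch^2/k}$ \cite{ADJ13}. Applying this in three orthogonal directions gives
\begin{equation}\label{diam}
\E_k(\diam Y)^4\le Ck^2 .
\end{equation}

\emph{Proof of \eqref{sharp}.} Let $j=\lceil\lambda N/R\rceil$, so that $j\le2\lambda N/R\le N/2$. In a uniform labeled tree on $N$ vertices, the path from $1$ to $2$ has at least $j$ edges with probability $\prod_{i=2}^j(1-i/N)\ge e^{-2j^2/N}$. So with at least half this probability the polymer has width at least $j/2$ in the $x$-direction. Each plane $x=\text{const}$ within this width passes within $\frac12$ of a monomer, and so meets $Y^R$ in area at least $2R^2$. Then $|Y^R|\ge jR^2\ge\lambda NR$. \qed

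\section{Attaching Disks to a Polymer}\label{s4}

A \emph{disk} of radius $r$ at height $h$ is the probe
\[
V(x,t)=1-\one_{|x-h|<1/2}\one_{t<r^2}.
\]
At transverse position $w$, it excludes monomer centers from a flat cylinder with center $(h,w)$. Monomers are bonded to it along its rim. In this section every monomer carries the activity $\zeta=e^{-1}$, and only finitely many orders in $\zeta$ are used.

\begin{lemma}\label{disks}
For any radii $r_1,\dots,r_n>0$ and any $M\ge1$, the clusters of $n$ disks and $M$ monomers have total weight $M^n\alpha_M$, modulo translations.
\end{lemma}

\emph{Proof.} The weight is the term of order $M$ in \eqref{GBP}, integrated over the heights $h_2,\dots,h_n$. Let $n_a$ be the number of gas particles in $(h_a-\frac12,h_a+\frac12)$. The hard core forces $n_a\le1$, so $O_a=1-n_a$. By Theorem~\ref{th1} we need the term of order $M$ in $-\langle n_1;\dots;n_n\rangle^{\rm T}$. By the Mayer expansion this is $\zeta^M(M!)^{-1}\int\varphi_M\,n_1\cdots n_n\,dx_1\cdots dx_M$, where $\varphi_M$ is the right side of \eqref{pl} for $u_{ij}(0)=U(|x_i-x_j|^2)$. Each integration over a height gives a factor $M$. What remains is $\zeta^M(M!)^{-1}\int\varphi_Mn_1\,dx=Ma_M\zeta^M$, by \eqref{pl} and \eqref{aN}. \qed
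\bigskip

{\bf Places Where a Disk Can Be Attached}

We start with two deterministic bounds for a polymer $Y$. Shrinking each Voronoi cell toward its center shows that
\begin{equation}\label{double}
|Y^u|\ge(u/R)^3|Y^R|\qquad(0<u\le R).
\end{equation}
If $\diam Y\ge R$, choose a maximal $R$-separated subset $\{p_1,\dots,p_J\}$ of $Y$. Then $J\ge c|Y^R|/R^3$. From each $p_j$ there is a chain of touching monomers, which we stop at the first monomer $p'_j$ with $|p'_j-p_j|\ge R/2$. For $1\le u\le R$, follow the polygonal line through this chain until it reaches distance $R/4$ from $p_j$. The $u/4$-neighborhood of this arc lies in $Y^u\cap B(p_j,R/2)$ and has volume at least $cu^2R$. So there is an absolute constant $c_*>0$ with
\begin{equation}\label{conn}
|Y^u|\ge c_*(u/R)^2|Y^R|\qquad(1\le u\le R\le\diam Y).
\end{equation}

For $q\in\R^3$ and a unit vector $\omega$, let $r=r(q,\omega)$ be the least distance from the line $q+\R\omega$ to a monomer $y\in Y$ with $|(y-q)\cdot\omega|<\frac12$. Put $r=\infty$ if there is no such monomer. This is the radius at which a disk with center $q$ and axis $\omega$ first touches $Y$. Given a scale $s$ and a unit vector $e\perp\omega$, define
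\[
\ell(e)=\min\big\{s,\ \max\{1,\dist(q+re,Y)\}\big\},\qquad H(q,\omega)=\avg_e\,\big(s/\ell(e)\big)^{1/4}.
\]
Thus $H$ is bounded when most of the rim is far from $Y$. We call $q$ \emph{good} if $\delta s\le r\le s$ and $H\le H_0$, where $\delta$ and $H_0$ are fixed in the next lemma. Let $\Gamma_s(\omega)$ be the volume of the set of good points. Since $\{r\le s\}\subset Y^{2s}$ for $s\ge1$, \eqref{double} gives
\begin{equation}\label{eight}
\Gamma_s(\omega)\le|\{q:r\le s\}|\le8|Y^s|.
\end{equation}

\begin{lemma}\label{geom}
There are absolute constants $\delta,H_0,s_0,c_0>0$ with the following property. Suppose that $s_0\le s\le\diam Y$ and
\begin{equation}\label{maxi}
|Y^u|/u\le2|Y^s|/s\qquad\text{for }1\le u\le s.
\end{equation}
Then $\avg_\omega\Gamma_s(\omega)\ge c_0|Y^s|$.
\end{lemma}

\emph{Proof.} Take the chains above with $R=s\ge4$. If $q\in B(p_j,s/4)$, the whole chain from $p_j$ to $p_j'$ lies in $B(q,s)$. If moreover the plane through $q$ normal to $\omega$ separates $p_j$ from $p_j'$, then for almost every $\omega$ the chain has a monomer at distance less than $\frac12$ from this plane, and so $r\le s$. By scaling, such pairs $(q,\omega)$ have measure at least $cs^3$. The balls $B(p_j,s/4)$ are disjoint, so for some absolute $c_1\in(0,1]$,
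\begin{equation}\label{hit}
\avg_\omega|\{q:r\le s\}|\ge c_1|Y^s| .
\end{equation}
Set $\delta=c_1/16$ and $s_0=1/\delta$. The set $\{r<\delta s\}$ lies in $Y^{2\delta s}$. By \eqref{maxi} its volume is at most $c_1|Y^s|/4$.

It remains to control $H$. Fix $\omega$ and $e$. Along a line in direction $e$, the function $r$ is either infinite or the distance to a fixed finite set. In the second case $q\mapsto q+re$ is a monotone Lipschitz map of the line. Its derivative is $1-\cos\theta$ almost everywhere, where $\theta\in[0,\pi]$ is the angle between $e$ and the direction in which the disk touches $Y$. A change of variables gives
\[
\int_{r<\infty}\one\{q+re\in Y^u\}\,(1-\cos\theta)\,dq\le|Y^u| .
\]
For almost every fixed $q$, the directions $e$ with $\theta<\theta_0$ have probability $\theta_0/\pi$. Using \eqref{eight} and \eqref{maxi}, and choosing $\theta_0=(u/s)^{1/3}$, we get for $1\le u\le s$
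\[
\avg_e|\{q:r\le s,\ q+re\in Y^u\}|\le C\theta_0|Y^s|+C\theta_0^{-2}|Y^u|\le C(u/s)^{1/3}|Y^s| .
\]
Multiply by $(s/u)^{1/4}$ and sum over dyadic $u$. This yields $\int_{r\le s}H\,dq\le C|Y^s|$. For large $H_0$, the set $\{r\le s,\ H>H_0\}$ therefore has volume at most $c_1|Y^s|/4$. By \eqref{hit} the lemma holds with $c_0=c_1/2$. \qed
\bigskip

{\bf The Weight of the Remaining Polymers}

Now let $\omega=\omega_0$ be the direction of the $x$-axis. Take a good point $q$ and the disk with center $q$ and radius $r=r(q,\omega_0)$. A cluster with this disk as its only probe is a family of non-overlapping polymers, each bonded to the rim. Call the family \emph{admissible} if it has at most $s^2$ monomers in all, and each of its members has diameter at most $s$ and does not overlap $Y$.

\begin{lemma}\label{dress}
For $s\ge s_0$, the admissible families have total weight at least $c_2s$, where $c_2>0$ is absolute.
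\end{lemma}

\emph{Proof.} By Lemma~\ref{disks} with $n=1$, the families with at most $s^2$ monomers have weight $\sum_{0\le M\le s^2}\beta_M\ge cs$. Let $\nu$ be the weight measure on single polymers that are bonded to the disk and have at most $s^2$ monomers. Call such a polymer \emph{bad} if it overlaps $Y$ or if its diameter $\Delta$ exceeds $s$. Removing the bad members of a family leaves an admissible family. Dropping the non-overlap constraints that involve bad members, we find
\[
cs\le e^{\nu({\rm bad})}\times(\text{weight of the admissible families}).
\]
So it suffices to bound $\nu({\rm bad})$.

A bad polymer that is bonded to the rim in direction $e$ has $\Delta+2\ge\ell(e)$. The measure $\nu$ is invariant under rotations about the axis of the disk. Hence
\begin{equation}\label{bad}
\nu({\rm bad})\le\avg_e\ell(e)^{-1/4}\int(\Delta+2)^{1/4}d\nu\le H_0s^{-1/4}\int(\Delta+2)^{1/4}d\nu .
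\end{equation}

To estimate the integral, fix the shape of the polymer and vary the relative position of the disk. Its height ranges over an interval of length at most $\Delta+1$. At a given height, its transverse position lies on the boundary of a union of planar disks of radius $r$, whose centers form a set of diameter at most $\Delta$. The bond measure is arc length divided by $2\pi r$. The sectors spanned by the boundary arcs lie in distinct Voronoi cells, so the length of the boundary is at most $2/r$ times the area of the union. This area is at most $\pi(r+\Delta)^2$. The shape therefore has attachment weight at most $(\Delta+1)(1+\Delta/r)^2$. By $r\ge\delta s$ and \eqref{diam},
\[
\int(\Delta+2)^{1/4}d\nu\le\sum_{k\le s^2}\alpha_k\,\E_k\Big[(\Delta+2)^{5/4}\Big(1+\frac{\Delta}{\delta s}\Big)^2\Big]\le C\sum_{k\le s^2}k^{-7/8}\le Cs^{1/4}.
\]
Inserting this in \eqref{bad} gives $\nu({\rm bad})\le C$. \qed
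\medskip

\begin{proposition}\label{avgprop}
There is an absolute constant $\lambda_0$ such that, for $1\le R\le\sqrt N$,
\[
\frac1N\sum_{k\le N}\PP_k\big(|Y^R|\ge\lambda_0NR\big)\le Ce^{-N/R^2}.
\]
\end{proposition}

\emph{Proof.} Suppose that $Y$ has at most $N$ monomers and $|Y^R|\ge\lambda_0NR$. Among the scales $R2^{-j}\ge1$ with $j\ge0$, let $s$ maximize $|Y^s|/s$. Then \eqref{maxi} holds and $|Y^s|\ge\lambda_0Ns$. If $\lambda_0$ is large, then $s\ge s_0$, because $|Y^s|\le5Ns^3$. Also $\diam Y\ge s$, because otherwise $|Y^s|\le34s^3\le34Ns$.

By Lemma~\ref{geom} and \eqref{eight}, a fraction at least $c_0/16$ of the directions $\omega$ satisfy $\Gamma_s(\omega)\ge m_s:=c_0\lambda_0Ns/2$. Rotation invariance of $\PP_k$ now gives
\begin{equation}\label{union}
\PP_k\big(|Y^R|\ge\lambda_0NR\big)\le C\sum_s\PP_k\big(\Gamma_s(\omega_0)\ge m_s\big),
\end{equation}
where the sum is over the scales $s=R2^{-j}\ge s_0$.

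Fix such an $s$, and let $n=\lfloor N/s^2\rfloor+1$. Then $n\ge2$ and $ns^2\le2N$. We build clusters with $n$ disks as follows.
\begin{enumerate}
\item Choose a polymer $Y$ with $k\le N$ monomers and $\Gamma_s(\omega_0)\ge m_s$.
\item Choose good points $q_1,\dots,q_n$ at mutual distances at least $6s$. Place a disk of radius $r(q_a,\omega_0)$ at $q_a$, bonded to $Y$.
\item Add an admissible family to each disk.
\end{enumerate}
Each disk and its family lie within distance $2s+\frac12$ of the center, so they do not interfere with the other disks and families. We thus obtain a cluster with at most $3N$ monomers. All choices can be recovered from it, since $Y$ is the only polymer bonded to more than one disk.

Integrate the weights of these clusters over the radii against $\prod_a2\pi r_a\,dr_a$ on $(0,s]^n$. Since $\int2\pi r\,dr\,\pi^{-1}\delta(t-r^2)=1$, the bond from $Y$ to disk $a$ becomes Lebesgue measure $dq_a$, with $r_a=r(q_a,\omega_0)$. For large $\lambda_0$ we have $n|B(0,6s)|\le m_s/2$, so the tuples in step 2 have volume at least $(m_s/2)^n$. By Lemma~\ref{dress}, step 3 contributes at least $(c_2s)^n$. Comparison with the total weight in Lemma~\ref{disks} gives
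\[
\Big(\frac{c_2sm_s}2\Big)^n\sum_{k\le N}\alpha_k\,\PP_k\big(\Gamma_s(\omega_0)\ge m_s\big)\le(\pi s^2)^n\sum_{M\le3N}M^n\alpha_M\le C(3\pi s^2N)^nN^{-1/2}.
\]
Now $\alpha_k\ge cN^{-3/2}$, so
\[
\frac1N\sum_{k\le N}\PP_k\big(\Gamma_s(\omega_0)\ge m_s\big)\le C\Big(\frac{12\pi}{c_0c_2\lambda_0}\Big)^n\le Ce^{-N/s^2},
\]
provided $\lambda_0$ is large. Finally, sum over $s$ in \eqref{union} and use $N/R^2\ge1$. \qed

\section{Polymers of Fixed Size and the Scaling Limit}\label{s5}

The average in Proposition~\ref{avgprop} appears because the families on the disks have variable size. We remove it with Lemma~\ref{cut}, which relates a polymer of size $N$ to two independent pieces of variable size.
\medskip

\emph{Proof of \eqref{upper}.} We may assume $N\ge2$. For a finite set $A$, put
\[
f_A(p)=\big(1-\dist(p,A)/R\big)_+,\qquad v(A)=\frac1{NR}\int f_A(p)\,dp .
\]
Since $\int f_A=\int_0^1|A^{tR}|\,dt$, \eqref{double} gives $|A^R|/4\le NR\,v(A)\le|A^R|$. We have $f_{A\cup B}=\max(f_A,f_B)=f_A+f_B-\min(f_A,f_B)$. Thus $v$ is monotone and subadditive, and
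\begin{equation}\label{grad}
\int\big|\nabla_y\,v(A\cup(B+y))\big|\,dy\le\frac1{NR^2}\int|A^R\cap(B^R+y)|\,dy\le16N\,v(A)\,v(B).
\end{equation}

Apply Lemma~\ref{cut} with
\[
\Phi=\min\{1,(v-2\lambda_0)_+\},\qquad X(y)=\frac{y}{N(1+|y|^2/N)^2}.
\]
We have $|X|\le N^{-1/2}$ and $\int|\dv X|\,dy\le C\sqrt N$. The function $\Phi(A\cup(B+y))$ vanishes for all $y$ unless $\max\{v(A),v(B)\}\ge\lambda_0$. It is constant in $y$ unless $\max\{v(A),v(B)\}\le2\lambda_0+1$. By \eqref{grad}, the integral in \eqref{cutf} is therefore bounded in absolute value by $C\sqrt N\,\one\{\max(v(A),v(B))\ge\lambda_0\}$.

Let $W$ be the average of $y_{ij}\cdot X(y_{ij})$ over $i\ne j$, and let $p_k=\PP_k(|Y^R|\ge\lambda_0NR)$. As $N^2\alpha_N\asymp\sqrt N$, H\"older's inequality and Proposition~\ref{avgprop} give
\[
\E_N[\Phi W]\le C\sum_{k=1}^{N-1}\beta_k\beta_{N-k}\,p_k\le C\Big(\sum_{k=1}^{N-1}(\beta_k\beta_{N-k})^{3/2}\Big)^{2/3}\Big(\sum_{k\le N}p_k\Big)^{1/3}\le Ce^{-N/(3R^2)} .
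\]
By Jensen's inequality, $W^{-1/2}$ is at most the average of $\sqrt N/|y_{ij}|+|y_{ij}|/\sqrt N$. So $\E_NW^{-1/2}\le C$ by \eqref{pairs} and \eqref{diam}. With $\lambda_2=4(2\lambda_0+1)$ we conclude that
\begin{equation}\label{base}
\PP_N\big(|Y^R|\ge\lambda_2NR\big)\le\E_N\Phi\le\big(\E_N[\Phi W]\big)^{1/3}\big(\E_NW^{-1/2}\big)^{2/3}\le Ce^{-N/(9R^2)}
\end{equation}
for all $1\le R\le\sqrt N$.

The Gaussian tail comes from using \eqref{base} at a smaller scale. Let $\lambda\ge\lambda_1:=\max\{35,\lambda_2/c_*\}$, and suppose that $|Y^R|\ge\lambda NR$. Then $\diam Y\ge R$, as in the proof of Proposition~\ref{avgprop}. Put $u=\max\{1,\lambda_2R/(c_*\lambda)\}\le R$. By \eqref{conn}, $|Y^u|\ge\lambda_2Nu$. If $u=1$ this is impossible, since $|Y^1|\le5N<\lambda_2N$. Otherwise \eqref{base} at scale $u$ gives \eqref{upper}.

The last assertion of Theorem~\ref{th3} follows by integrating \eqref{upper} and applying Jensen's inequality to \eqref{lower}. \qed
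\medskip

\emph{Proof of Corollary~\ref{cor}.} Tightness follows from \eqref{diam} and $0\in K_N$. By Skorokhod's theorem we may assume almost sure convergence along the subsequence. Then $\mu$ is a probability measure on $K$. For fixed $r\le\frac12$ and large $N$ we have $K_N^{r/2}\subset K^r\subset K_N^{2r}$. So \eqref{upper}, \eqref{lower} and Fatou's lemma give
\[
\PP\big(|K^r|>2\lambda_1r\big)\le Ce^{-c/r^2},\qquad\E\big[r/|K^r|\big]\le C .
\]
By the Borel--Cantelli lemma along dyadic $r$, the first bound gives $\limsup|K^r|/r\le4\lambda_1$. By Fatou's lemma, the second shows that this limit superior is positive. In particular, for small $r$ the set $K$ is covered by $Cr^{-2}$ balls of radius $r$, so its upper Minkowski dimension is at most $2$.

From \eqref{pairs} we get, for open balls,
\begin{equation}\label{energy}
\E\int\mu(B(y,r))\,\mu(dy)\le4r^2 .
\end{equation}
Hence $\iint|y-y'|^{-\sigma}\mu(dy)\mu(dy')$ is almost surely finite for every $\sigma<2$. The energy criterion \cite[Chapter 8]{Mat95} shows that the Hausdorff dimension of $K$ is at least $2$. Both dimensions therefore equal $2$.

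Finally, fix $\epsilon>0$. By \eqref{energy}, the points $y$ with $\mu(B(y,r))>r^{2-\epsilon}$ have expected $\mu$-measure at most $4r^\epsilon$. By the covering bound, for small $r$ the points with $\mu(B(y,r))<r^{2+\epsilon}$ have $\mu$-measure at most $Cr^\epsilon$. Both bounds are summable over dyadic $r$, which proves the statement about the local dimension of $\mu$. \qed

\end{document}
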